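\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\bC}{{\bf C}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\dbd}{i\partial\overline{\partial}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cO}{{\cal O}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Fut}{{\rm Fut}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\reg}{{\rm reg}}

\begin{document}

\title{K\"ahler-Einstein metrics on Fano manifolds: heat kernels and a short proof of existence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A compact K\"ahler manifold with negative or vanishing first Chern class carries a K\"ahler-Einstein metric, by the theorems of Aubin and Yau. A Fano manifold need not. Yau proposed that existence should be governed by algebro-geometric stability, and the relevant condition, K-stability, was formulated by Tian \cite{Ti97} and put in algebraic form by Donaldson. Our purpose is to give a short proof of the main theorem of Chen, Donaldson and Sun \cite{CDS} (see also Tian \cite{Ti15}).

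\begin{thm}\label{main}
Every K-stable Fano manifold $X$ carries a K\"ahler-Einstein metric.
\end{thm}

We use the definition of \cite{CDS}, which is recalled in Section 5. It is the condition often called K-polystability. Thus $X$ may have holomorphic vector fields, and only degenerations with normal, log terminal central fibre are tested.

The proofs known to us are of two kinds. The first kind deforms a metric, by varying a cone angle \cite{CDS,Ti15}, along Aubin's path \cite{Sz,DSz}, or by the Ricci flow \cite{CSW}. It rests on the structure theory of Gromov-Hausdorff limits and their tangent cones, due to Cheeger, Colding and Tian, or on a parabolic version of that theory. The second kind starts from a uniform stability condition \cite{BBJ,Li22,Zh} (see \cite{Tr} for general polarisations). To reach Theorem \ref{main} it needs the theorems of Li-Xu \cite{LX} and Liu-Xu-Zhuang \cite{LXZ}, and through them the minimal model program and the boundedness of complements. The proof below uses neither body of theory. It also makes no use of geodesics of K\"ahler metrics or of energy functionals.

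In more detail, we prove three results. The first is the partial $C^0$-estimate, which is the hard step in proofs of the first kind. Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and $L$ a Hermitian holomorphic line bundle with curvature $\omega$. Write $\rho_k=\sum|s_j|^2$, where $(s_j)$ is an $L^2$-orthonormal basis of $H^0(X,L^k)$.

\begin{thm}\label{partial}
Given $n$ and $\kappa>0$ there are an integer $m_0\geq1$ and a number $c_0>0$ such that, if
\begin{equation}\label{hyp}
\Ric(\omega)\geq0,\qquad {\rm Vol}\,B(x,r)\geq\kappa r^{2n}\quad(x\in X,\ 0<r\leq1),
\end{equation}
then $\rho_{m_0}\geq c_0$ on $X$.
\end{thm}

The statement is not new. Estimates of this type were conjectured by Tian, and proved by Donaldson-Sun \cite{DS} under two-sided Ricci bounds, by Sz\'ekelyhidi \cite{Sz} along Aubin's path, and by Liu-Sz\'ekelyhidi \cite{LS} under a lower Ricci bound. Our main contribution is the proof in Section 2. As in \cite{DS}, we project an approximately holomorphic section to a holomorphic one. But our section is given by a formula, as the heat kernel of $L^k$ divided by a power of the scalar heat kernel, and its error is bounded by a Bochner calculation on $X$ itself. No limit space is needed, and the constants are effective.

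Now let $X$ be Fano. Let $\alpha\in2\pi c_1(X)$ be $1/r$ times the Fubini-Study form of an embedding by $|-rK_X|$, and consider Aubin's path
\begin{equation}\label{path}
\Ric(\omega)=t\omega+(1-t)\alpha,\qquad\omega\in2\pi c_1(X).
\end{equation}
By a $\bQ$-Fano variety we mean a normal projective variety with log terminal singularities and ample anticanonical class. We write $Z$ for homogeneous coordinates on $\bP^N$.

\begin{thm}\label{limit}
Let $\omega_i$ solve (\ref{path}) with parameters $t_i<1$, where $t_i\to T\in(0,1]$. There are an embedding $X\subset\bP^N$ by some $|-mK_X|$ and invertible matrices $A_i$ such that, along a subsequence,
\begin{enumerate}
\item $A_i\to A\neq0$, and $X_i=A_i^{-1}X$ converges in the Hilbert scheme to a $\bQ$-Fano variety $W$ which lies in no hyperplane;
\item the $\omega_i$, regarded as metrics on $X_i$, converge smoothly on compact sets to a K\"ahler metric $\omega$ on $U=W_\reg\setminus\{AZ=0\}$.
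\end{enumerate}
\end{thm}

Let $\Gamma\subset GL(N+1,\bC)$ be the group of matrices $g$ which preserve $W$ and, in the case $T<1$, also satisfy $Ag\in\bC^*A$. In that case define $a(\xi)$, for $\xi\in\Lie(\Gamma)$, by $A\xi=a(\xi)A$. When $T=1$ we put $a(\xi)=0$.

\begin{thm}\label{group}
The group $\Gamma$ is reductive. For a one-parameter subgroup $\lambda(z)=z^\xi$ of $\Gamma$,
$$\Fut(W,\lambda)=\frac{1-T}{2m}\,\bigl(F_0-a(\xi)\bigr),$$
where $F_0$ is the mean weight of $\lambda$, defined in (\ref{fut}) below.
\end{thm}

These two theorems are proved in Sections 3 and 4, and Theorem \ref{main} is deduced in Section 5. The plan of this second half is that of \cite{CDS}, and the closest earlier argument is that of Datar and Sz\'ekelyhidi \cite{DSz}. There are two economies. First, we record the limit of $\alpha$ by the single matrix $A$, where \cite{DSz} takes a limiting current and approximates it by divisors. Second, we prove reductivity by Matsushima's eigenfunction method, as Tian does in the conical case \cite{Ti15}, so the convexity and uniqueness theorems of \cite{Be,BBEGZ} are not required. Results taken from the literature are stated where they are used, and all of them predate \cite{CDS}. Two known algebraic facts are proved in the appendices.

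\section{Proof of Theorem \ref{partial}}

\subsection{Overview}

In this section we assume (\ref{hyp}), and $C,c$ denote positive constants depending only on $n,\kappa$. The hypothesis persists when $(L,\omega)$ is replaced by $(L^k,k\omega)$ with $k\geq1$. Integrals are taken with respect to $\omega^n/n!$, and $\|\cdot\|$ is the $L^2$ norm. On functions, sections and tensors we put
$$\Delta=-\tfrac12\nabla^*\nabla=\tfrac12\sum_j(\nabla_j\nabla_{\bar j}+\nabla_{\bar j}\nabla_j),$$
in a unitary frame. Fix $x\in X$. Let $H=H_t$ be the solution of $\p_tH=\Delta H$ with initial value $\delta_x$. Let $G=G_t$ be the section of $L$ solving the same equation, with initial value $\delta_x$ times a unit vector in $L_x$. We use the following classical facts.

\begin{itemize}
\item The estimates of Li and Yau \cite{LY}: $\Delta\log H\geq-n/t$ for all $t$, and
\begin{equation}\label{gauss}
C^{-1}t^{-n}e^{-Cd^2/t}\leq H_t\leq Ct^{-n}e^{-d^2/(Ct)}\qquad(0<t\leq1),
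\end{equation}
where $d$ is the distance to $x$. In particular $H_t\leq C$ for $t\geq1$.
\item Kato's inequality \cite{HSU}: $|G|\leq H$. This holds for the heat kernel of any unitary connection.
\item The Bochner-Kodaira formulae: on sections of $L^k$, including $k=0$, we have $\db^*\db=-\Delta-nk/2$ and
\begin{equation}\label{comm}
\db\Delta=(\Delta-k-\tfrac12\Ric)\db,\qquad\nabla^{1,0}\Delta=(\Delta+k-\tfrac12\Ric)\nabla^{1,0}.
\end{equation}
\item H\"ormander's estimate, valid since $\Ric\geq0$: if $v$ is a smooth section of $L^k$, $k\geq1$, then its orthogonal projection $s$ to $H^0(X,L^k)$ satisfies $\|v-s\|\leq\|\db v\|$.
\end{itemize}

\begin{lem}\label{smooth}
If $s$ is a function or a section of $L$, then $|e^\Delta s|+|\nabla e^\Delta s|\leq C\|s\|$. Consequently a holomorphic section of $L^k$ satisfies $|s|+|\nabla s|\leq C(n,\kappa,k)\|s\|$.
\end{lem}

\begin{proof}
Put $s_t=e^{t\Delta}s$. The spectral theorem gives $\|s_{1/2}\|+\|\nabla s_{1/2}\|\leq C\|s\|$. By (\ref{comm}), the functions $|s_t|$, $|\db s_t|$ and $e^{-t}|\nabla^{1,0}s_t|$ are subsolutions of the heat equation, so (\ref{gauss}) bounds them at $t=1$. For the last statement, rescale to $k=1$ and use $e^\Delta s=e^{-n/2}s$.
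\end{proof}

Our construction is suggested by the flat model $\bC^n$, with $\omega=\dbd|z|^2$. There $H=(2\pi t)^{-n}e^{-|z|^2/t}$, while $G_t$ is a multiple of $e^{-|z|^2/(e^t-1)}$ times the holomorphic Gaussian section. So $H^{-\gamma}G$ is holomorphic, where
$$\gamma=\gamma(t)=\frac{t}{e^t-1}\in(0,1).$$
On $X$ we shall bound $\db(H^{-\gamma}G)$ in terms of
$$D(t)=n-t\int_X|\db\log H|^2H.$$
Subsection 2.2 shows that $D$ is small at most scales, and 2.3 proves the bound. There remains the danger that $G$ itself is very small, because of holonomy around short loops. In 2.4 we show that this cannot happen for all powers of $L$.

\subsection{Entropy}

Define an operator on time-dependent functions, sections and tensors by $\cD f=H^{-1}(\p_t-\Delta)(Hf)$. For functions, $\frac{d}{dt}\int fH=\int(\cD f)H$. The product rule is
\begin{equation}\label{prod}
\cD(ff')=(\cD f)f'+f\,\cD f'-\sum_j(\nabla_jf\,\nabla_{\bar j}f'+\nabla_{\bar j}f\,\nabla_jf').
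\end{equation}
Put $b=\db\log H$. Since $Hb=\db H$, formula (\ref{comm}) gives $\cD b=-\frac12\Ric\,b$. Let $E$ be the difference between $\nabla b$ and its value in the flat model:
$$E_{j\bar k}=\nabla_jb_{\bar k}+t^{-1}\delta_{jk},\qquad E_{\bar j\bar k}=\nabla_{\bar j}b_{\bar k}.$$
The next lemma is a form of the entropy monotonicity of Ni \cite{Ni}.

\begin{lem}\label{entropy}
We have $0\leq D\leq n$, and
$$(tD)'\geq t^2\int_X|E|^2H,\qquad\int_0^1D(t)\,\frac{dt}{t}\leq C.$$
\end{lem}

\begin{proof}
Let $I=\int|b|^2H=-\int(\Delta\log H)H$. The Li-Yau inequality gives $I\leq n/t$, which is the first claim. By (\ref{prod}) and $\Ric\geq0$,
$$\cD|b|^2\leq-|\nabla b|^2=-|E|^2+\frac2t\Delta\log H+\frac n{t^2}.$$
Hence $I'\leq-\int|E|^2H-2I/t+n/t^2$, which is the second claim. Finally, the function $-\int H\log(t^nH)$ has derivative $I-n/t=-D/t$. It is bounded on $(0,1]$, because (\ref{gauss}) gives $|\log(t^nH)|\leq C(1+d^2/t)$ and, with Bishop's volume bound, $\int d^2H\leq Ct$.
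\end{proof}

\subsection{An approximately holomorphic section}

The following inequality is the main point of the paper.

\begin{prop}\label{key}
For all $t>0$,
$$\int_X\bigl|\db G-\gamma\,G\,\db\log H\bigr|\leq\sqrt{D(t)/t}.$$
\end{prop}

\begin{proof}
Put $\sigma=G/H$ and $J(t)=\int|\nabla\sigma|^2H$. Then $|\sigma|\leq1$ and $\cD\sigma=0$, so $\cD|\sigma|^2=-|\nabla\sigma|^2$ and
\begin{equation}\label{J}
\int_0^\infty J(t)\,dt\leq1.
\end{equation}
Let $\beta=H^{-1}\db G=\db\sigma+\sigma b$, and
\begin{equation}\label{eta}
\eta=\beta-\gamma\sigma b=\db\sigma+(1-\gamma)\sigma b.
\end{equation}
We have to estimate $M(t)=\int|\eta|H$. By (\ref{comm}) and (\ref{prod}),
$$\cD\beta=-\beta-\tfrac12\Ric\,\beta,\qquad\cD(\sigma b)=-\tfrac12\Ric\,(\sigma b)+t^{-1}(\beta-\sigma b)-E\cdot\nabla\sigma,$$
where $(E\cdot\nabla\sigma)_{\bar k}=\sum_j(E_{\bar j\bar k}\nabla_j\sigma+E_{j\bar k}\nabla_{\bar j}\sigma)$. Therefore
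$$\cD\eta=-\tfrac12\Ric\,\eta-\Bigl(1+\frac\gamma t\Bigr)\beta+\Bigl(\frac\gamma t-\gamma'\Bigr)\sigma b+\gamma\,E\cdot\nabla\sigma.$$
The function $\gamma$ satisfies $\gamma/t-\gamma'=\gamma(1+\gamma/t)$, so this reads
$$\cD\eta=-\tfrac12\Ric\,\eta-\Bigl(1+\frac\gamma t\Bigr)\eta+\gamma\,E\cdot\nabla\sigma.$$
Now $1+\gamma/t=(1-e^{-t})^{-1}\geq1/t$. It follows that
$$\cD|\eta|\leq-t^{-1}|\eta|+|E|\,|\nabla\sigma|$$
in the weak sense, as one sees by applying $\cD$ to $(|\eta|^2+\epsilon^2)^{1/2}$ and letting $\epsilon\to0$. Multiply by $tH$ and integrate. By the Cauchy-Schwarz inequality, (\ref{J}) and Lemma \ref{entropy}, for $0<\tau<t$,
$$tM(t)-\tau M(\tau)\leq\Bigl(\int_\tau^ts^2\int_X|E|^2H\,ds\Bigr)^{1/2}\Bigl(\int_\tau^tJ\,ds\Bigr)^{1/2}\leq\sqrt{tD(t)}.$$
By (\ref{eta}), $M(\tau)\leq\sqrt{J(\tau)}+\sqrt{n/\tau}$. By (\ref{J}) there is a sequence $\tau\to0$ with $J(\tau)\leq1/\tau$, and along it $\tau M(\tau)\to0$.
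\end{proof}

For $k\in\bZ$, let $p_k(t)$ be the value at $(x,x)$ of the kernel of $e^{t\Delta}$ on $L^k$. In terms of orthonormal eigensections, $p_k(t)=\sum_je^{-\mu_jt}|\phi_j(x)|^2$ with $\mu_j\geq0$. Thus $p_k$ is positive, non-increasing and log-convex. Also $p_{-k}=p_k$ and $p_1(2t)=\|G_t\|^2$.

\begin{prop}\label{peak}
For every $k\geq1$,
$$k^{-n}p_k(6/k)\leq C\bigl(k^{-n}\rho_k(x)\bigr)^{1/2}+C\,D(3/k)^{1/12}.$$
\end{prop}

\begin{proof}
Replacing $(L,\omega)$ by $(L^k,k\omega)$, we may take $k=1$. By (\ref{J}), choose $t\in[2,3]$ with $J(t)\leq1$. At this time $\gamma<1/3$, and $\int|\eta|^2H\leq C$ by (\ref{eta}). Lemma \ref{smooth}, applied to $G_{t-1}$ and $H_{t-1}$, gives $|\eta|H\leq|\db G|+|\db H|\leq C$. Hence Proposition \ref{key} and the monotonicity of $tD$ give $\int|\eta|^2H^2\leq CD(3)^{1/2}$.

Set $v=H^{-\gamma}G$, so that $\db v=H^{1-\gamma}\eta$. By H\"older's inequality, and since $D\leq n$,
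$$\|\db v\|^2\leq\Bigl(\int|\eta|^2H^2\Bigr)^{1-2\gamma}\Bigl(\int|\eta|^2H\Bigr)^{2\gamma}\leq CD(3)^{1/6}.$$
From $|G|\leq H\leq C$ and $\int H=1$ we get $\|v\|,\|G\|\leq C$, and
$$\langle v,G\rangle_{L^2}=\int H^{-\gamma}|G|^2\geq c\|G\|^2\geq c\,p_1(6).$$
Let $s$ be the holomorphic projection of $v$. Then $|\langle s,G\rangle_{L^2}|=e^{-nt/2}|s(x)|\leq\rho_1(x)^{1/2}\|v\|$, while $|\langle v-s,G\rangle_{L^2}|\leq\|\db v\|\,\|G\|$. Adding these gives the result.
\end{proof}

\subsection{Holonomy and the circle bundle}

We now treat all powers of $L$ at once, by working on the unit circle bundle. The argument is analogous to Anderson's bound on fundamental groups by volume comparison on a covering space \cite{An}.

\begin{prop}\label{circle}
There are $\Lambda>1$ and $c>0$, depending only on $n,\kappa$, such that for each $\tau\in(0,\Lambda^{-1}]$ some integer $k$ satisfies
$$\Lambda^{-1}\leq k\tau\leq\Lambda,\qquad k^{-n}p_k(6/k)\geq c.$$
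\end{prop}

\begin{proof}
Let $Y\to X$ be the unit circle bundle of $L$, with connection form $\vartheta$ of period $2\pi$. Give $Y$ the metric $\tau^{-1}g+\tau^{-2}\vartheta^2$, where $g$ is the metric of $X$. The fibres are geodesics of length $2\pi/\tau$. Up to sign, $d(\tau^{-1}\vartheta)$ is the K\"ahler form of $\tau^{-1}g$, which is parallel. So by O'Neill's formulae the Ricci curvature of $Y$ is $n/2$ in the vertical direction, is that of $\tau^{-1}g$ minus $1/2$ in horizontal directions, and has no mixed terms. Thus $\Ric_Y\geq-1/2$.

By the Cheeger-Yau theorem \cite{CY}, the heat kernel of $Y$ on the diagonal is at least that of the hyperbolic space of the same dimension with Ricci curvature $-1/2$. Under Fourier expansion along the fibres, functions of frequency $k$ on $Y$ are sections of $L^k$, and $\Delta_Y$ acts on them as $\tau\Delta-k^2\tau^2/2$. So the comparison at time $1$ says that
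\begin{equation}\label{fourier}
\sum_{k\in\bZ}\tau e^{-k^2\tau^2/2}\;\tau^np_k(\tau)\geq c_n>0.
\end{equation}
Kato's inequality and (\ref{gauss}) give $t^np_k(t)\leq C$ for all $k$ and all $t\leq1$. Hence the terms of (\ref{fourier}) with $|k|\tau<\Lambda^{-1}$ contribute at most $3C/\Lambda$, and those with $|k|\tau>\Lambda$ at most $2C\int_{\Lambda-1}^\infty e^{-y^2/2}dy$. Fix $\Lambda$ so that these add up to less than $c_n/2$. Since $\sum\tau e^{-k^2\tau^2/2}\leq4$, there is a $k$ in the required range with $\tau^np_k(\tau)\geq c_n/8$.

For this $k$ we have $p_k(\tau)/p_k(\tau/2)\geq c$. Monotonicity and log-convexity now give
$$p_k(6/k)\geq p_k(6\Lambda\tau)\geq p_k(\tau)\Bigl(\frac{p_k(\tau)}{p_k(\tau/2)}\Bigr)^{12\Lambda-2}\geq c\tau^{-n}\geq c\Lambda^{-n}k^n.$$
\end{proof}

\subsection{Choice of scale}

Let $r_0\in(0,1)$. By Lemma \ref{entropy} there is an $r\in[r_0,1]$ with $D(r)\leq C/|\log r_0|$. Apply Proposition \ref{circle} with $\tau=r/(3\Lambda)$. The resulting $k$ has $\Lambda^{-2}r\leq3/k\leq r$. As $tD$ is non-decreasing, $D(3/k)\leq\Lambda^2D(r)$. Proposition \ref{peak} then gives
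$$c\leq C\bigl(k^{-n}\rho_k(x)\bigr)^{1/2}+C|\log r_0|^{-1/12}.$$
Fix $r_0=r_0(n,\kappa)$ so that the last term is at most $c/2$, and put $k_0=\lceil3\Lambda^2/r_0\rceil$. We have shown that for each $x$ there are $1\leq k\leq k_0$ and $s\in H^0(X,L^k)$ with $\|s\|=1$ and $|s(x)|\geq c$. Take $m_0=k_0!$. By Lemma \ref{smooth} the section $s^{m_0/k}$ has $L^2$ norm at most $C$, and its norm at $x$ is at least $c^{m_0/k}$. This proves Theorem \ref{partial}. Taking further powers gives a lower bound on $\rho_m$, depending on $m$, for each multiple $m$ of $m_0$.

\section{Proof of Theorem \ref{limit}}

\subsection{Projective embeddings}

From now on $L=K_X^{-1}$, and constants are independent of $i$. We may assume $t_i\geq T/2$. Then $\Ric(\omega_i)\geq\frac T2\omega_i$ and the volume is fixed, so the theorems of Myers and Bishop-Gromov give a diameter bound and (\ref{hyp}) with a uniform $\kappa$. Choose metrics $h_i$ on $L$ with curvature $\omega_i$.

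Fix a common multiple $m\geq(n+1)m_0$ of $m_0$ and $r$, so large that $H^0(X,L^m)$ is spanned by products of sections of $L^r$. The $(m/r)$-th power of the Hermitian form defining $\alpha$ is then a positive definite form. So there is a basis $e=(e_0,\dots,e_N)$ of $H^0(X,L^m)$ with $\alpha=m^{-1}\dbd\log|e|^2$. We embed $X$ by this basis.

Let $X_i\subset\bP^N$ be the image of $X$ under a basis $Z$ which is orthonormal for $(h_i,\omega_i)$. Then $e$ is a constant multiple of $A_iZ$, for a matrix $A_i$ of operator norm $1$. Thus $X_i=A_i^{-1}X$, and on $X_i$ we have $\alpha=m^{-1}\dbd\log|A_iZ|^2$. Put $\omega_{FS}=m^{-1}\dbd\log|Z|^2$ and $u_i=-m^{-1}\log\rho_m$. Theorem \ref{partial} and Lemma \ref{smooth} give
\begin{equation}\label{bounds}
\omega_i=\omega_{FS}+\dbd u_i,\qquad|u_i|+|\nabla u_i|_{\omega_i}\leq C,\qquad\omega_{FS}\leq C\omega_i
\end{equation}
on $X_i$. In particular $h_i^m$ is uniformly equivalent to the Fubini-Study metric on $\cO(1)$. Pass to a subsequence so that $A_i\to A$ and $X_i$ converges in the Hilbert scheme to a subscheme $W$. As a flat limit of varieties, $W$ is connected and all its irreducible components have dimension $n$.

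The use of Skoda's theorem in the next lemma is due to Chi Li \cite{Li12}.

\begin{lem}\label{poly}
For $k\geq1$, each $s\in H^0(X_i,\cO(k))$ is the restriction of a homogeneous polynomial of degree $k$ whose coefficients are at most $C_k\|s\|$.
\end{lem}

\begin{proof}
We use the following case of Skoda's division theorem \cite{Sk}. Let $M,F$ be line bundles on a projective $n$-fold, where $F$ has a smooth metric of semipositive curvature. Let $g=(g_j)$ be sections of $M$ without common zero, and let $l\geq n+2$. Then every $f\in H^0(K_X\otimes M^l\otimes F)$ can be written as $\sum g_jf_j$, with $f_j$ holomorphic and
$$\int\sum|f_j|^2|g|^{-2(l-1)}\leq(n+1)\int|f|^2|g|^{-2l}.$$
Take $M=L^{m_0}$ with an orthonormal basis $g$, and $F=K_X^{-1}$ with the metric defined by $\omega_i^n$, whose curvature is $\Ric(\omega_i)\geq0$. Since $|g|^2=\rho_{m_0}$ is bounded above and below, we get $\|f_j\|\leq C_l\|f\|$. Starting from $s$, divide repeatedly until the quotients are sections of $L^m$; this is possible because $m\geq(n+1)m_0$. The quotients are linear forms in $Z$ with coefficients at most $C_k\|s\|$. By Lemma \ref{smooth}, each product of $m/m_0$ of the $g_j$ is a linear form in $Z$ with bounded coefficients. The lemma follows.
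\end{proof}

It follows that $W$ is reduced. Indeed, suppose a polynomial $P$ of large degree vanishes on the support of $W$. Its $L^2$ norm on $X_i$ tends to $0$, so there are polynomials $P_i\to0$ with $P-P_i$ in the ideal of $X_i$. Hence $P$ is in the ideal of $W$. Similarly $W$ lies in no hyperplane, since a linear form has the same $L^2$ norm on every $X_i$. By flatness, $X_i$ converges to $W$ smoothly and with multiplicity one near each point of $W_\reg$.

\subsection{Cut-off functions and normality}

Let $Q$ be any homogeneous polynomial, of degree $d\geq1$, which vanishes on the singular set of $W$ but on no component of $W$. Scale it so that $q=\log(|Z|^{2d}/|Q|^2)\geq0$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R=\chi(q/R)$. On $X_i\setminus\{Q=0\}$ we have $\dbd q=dm\,\omega_{FS}\leq C\omega_i$. Therefore
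$$\int_{X_i\cap\{q<2R\}}|\db q|^2=\int_{X_i}(2R-q)_+\,\Delta q\leq CR,$$
and so
\begin{equation}\label{cut}
\int_{X_i}|\nabla\chi_R|^2\leq C/R.
\end{equation}

\begin{lem}\label{normal}
$W$ is normal, hence irreducible, and every section of $\cO(1)$ on $W$ is a linear form.
\end{lem}

\begin{proof}
It suffices to show that for $k\geq1$ each section $\sigma$ of $\cO(k)$ on the normalisation of $W$ is given by a polynomial. On the smooth affine variety $W\setminus\{Q=0\}$ we can write $\sigma$ as a polynomial divided by a power of $Q$. This extends $\sigma$ holomorphically to $\bP^N\setminus\{Q=0\}$. For fixed $R$ and large $i$ we have $|\sigma|\leq1+\sup_{W_\reg}|\sigma|$ on $X_i\cap{\rm supp}\,\chi_R$. By (\ref{cut}) and H\"ormander's estimate there are holomorphic sections $s_{i,R}$ on $X_i$ with
$$\|s_{i,R}-\chi_R\sigma\|^2\leq C/R,\qquad\|s_{i,R}\|\leq C.$$
By Lemma \ref{poly} these are polynomials with bounded coefficients. Take a subsequential limit as $i\to\infty$, and then as $R\to\infty$. Since $\omega_{FS}^n\leq C\omega_i^n$, the limiting polynomial equals $\sigma$ on $W\setminus\{Q=0\}$.
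\end{proof}

\subsection{The limiting equation}

A section $\Omega$ of $K^m\otimes\cO(1)$ defines a volume form $|\Omega|^{2/m}$. If locally $\Omega=F\,(dz_1\wedge\dots\wedge dz_n)^m\otimes Z_0$, this form is $(|FZ_0|/|Z|)^{2/m}$ times Lebesgue measure. Where $F\neq0$ its Ricci form is $\omega_{FS}$. On $X_i$ the bundle $K^m\otimes\cO(1)$ is trivial. For a suitably scaled trivialising section $\Omega_i$, equation (\ref{path}) becomes
\begin{equation}\label{MAi}
\omega_i^n=e^{-t_iu_i}\bigl(|A_iZ|/|Z|\bigr)^{-2(1-t_i)/m}|\Omega_i|^{2/m},
\end{equation}
since the two sides have the same Ricci form. By (\ref{bounds}),
$$C^{-1}\bigl(|A_iZ|/|Z|\bigr)^{2/m}\omega_{FS}^n\leq|\Omega_i|^{2/m}\leq C\omega_i^n.$$
The upper bound controls the total mass. So near a point of $W_\reg$ the local coefficients $F_i$ are uniformly bounded, by the mean value inequality for $|F_i|^{2/m}$. A subsequence of the $\Omega_i$ therefore converges to a holomorphic section $\Omega$ over $W_\reg$. The lower bound shows that $\Omega\neq0$ on $U$, which is non-empty because $W$ lies in no hyperplane. By Hurwitz's theorem $\Omega$ has no zeros on $W_\reg$.

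Thus $-mK_W$ is Cartier, with line bundle $\cO(1)$. By Fatou's lemma $|\Omega|^{2/m}$ has finite mass. On a resolution of $W$ this says that every discrepancy exceeds $-1$. So $W$ is $\bQ$-Fano.

Near a compact subset of $U$, (\ref{bounds}) and (\ref{MAi}) give $C^{-1}\omega_{FS}\leq\omega_i\leq C\omega_{FS}$. Hence $u_i$, and with it the right hand side of (\ref{MAi}), is uniformly Lipschitz there. We apply the complex Evans-Krylov estimate \cite{Wa}: a $C^2$ plurisubharmonic solution of $\det(\phi_{j\bar k})=f$ satisfies an interior $C^{2,\epsilon}$ bound, for some $\epsilon>0$, in terms of bounds on $|\phi|$, $\Delta\phi$, $1/f$ and a H\"older norm of $f$. By the Schauder estimates, a subsequence of the $u_i$ converges smoothly on compact subsets of $U$ to a function $u$. The metric $\omega=\omega_{FS}+\dbd u$ satisfies
\begin{equation}\label{MA}
\omega^n=e^{-Tu}\bigl(|AZ|/|Z|\bigr)^{-2(1-T)/m}|\Omega|^{2/m}.
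\end{equation}
This proves Theorem \ref{limit}. Note that $(U,\omega)$ has finite volume and inherits the bounds (\ref{bounds}). It also inherits (\ref{cut}), and by the choice of $Q$ we can make $\chi_R$ compactly supported in any given non-empty Zariski open subset of $U$.

\section{The stabiliser and its Futaki invariant}

In this section we prove Theorem \ref{group}. Unless stated otherwise, integrals and operators refer to $(U,\omega)$.

\begin{lem}\label{moser}
Let $\psi$ be a bounded smooth real function on a non-empty Zariski open set $U'\subset U$, with $\Delta\psi\geq-T\psi$. Then $\sup\psi\leq C\|\psi\|$, where $C$ is independent of $\psi$ and $U'$.
\end{lem}

\begin{proof}
The bounds on Ricci curvature, diameter and volume give a uniform Sobolev inequality $\|f\|_{L^{2p}}\leq C(\|\nabla f\|+\|f\|)$ on the $X_i$, for some $p>1$ \cite{Cr}. It passes to compactly supported functions on $U$. Take $\chi_R$ supported in $U'$ and $l\geq1$. Multiplying the hypothesis by $\chi_R^2\psi_+^{2l-1}$ and integrating by parts gives
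$$\int|\nabla(\chi_R\psi_+^l)|^2\leq Cl\int\psi_+^{2l}+C\int\psi_+^{2l}|\nabla\chi_R|^2.$$
The last term tends to $0$ as $R\to\infty$. Hence $\|\psi_+\|_{L^{2lp}}\leq(Cl)^{1/(2l)}\|\psi_+\|_{L^{2l}}$, and we iterate with $l=1,p,p^2,\dots$.
\end{proof}

Let $\xi$ be a matrix such that $g_s=e^{s\xi}$ preserves $W$ for $s\in\bC$, and let $v_\xi$ be the induced $(1,0)$ vector field. Holomorphic functions on $W_\reg$ are constant, so $g_s^*\Omega=e^{sc(\xi)}\Omega$, where $c$ is linear and $c({\rm Id})=1$. On $U\cap g_s^{-1}U$ we have $g_s^*\omega=\omega+\dbd\psi_s$, where $\psi_s$ is the bounded function
$$\psi_s=u\circ g_s-u+\frac1m\log\frac{|g_sZ|^2}{|Z|^2}.$$
Pulling back (\ref{MA}) gives
\begin{equation}\label{pull}
\log\frac{(\omega+\dbd\psi_s)^n}{\omega^n}=-T\psi_s+\frac2m{\rm Re}\,(sc(\xi))-\frac{1-T}m\log\frac{|Ag_sZ|^2}{|AZ|^2}.
\end{equation}
Define, on $U$,
$$\theta_\xi=\frac{\p\psi_s}{\p s}\Big|_{s=0}=\frac{\langle\xi Z,Z\rangle}{m|Z|^2}+v_\xi(u).$$
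Then $\iota_{v_\xi}\omega=i\db\theta_\xi$, which we write as $v_\xi={\rm grad}\,\theta_\xi$. Differentiating (\ref{pull}) gives
\begin{equation}\label{eigen}
\Delta\theta_\xi+T\theta_\xi=\frac1m\Bigl(c(\xi)-(1-T)\frac{\langle A\xi Z,AZ\rangle}{|AZ|^2}\Bigr).
\end{equation}
For $\xi\in\Lie(\Gamma)$ the right hand side is the constant $(c(\xi)-(1-T)a(\xi))/m$.

Let $\cE$ be the space of bounded complex functions on $U$ with $\Delta\theta=-T\theta$. It is spanned by its real elements. For real $\theta\in\cE$, integration by parts gives
\begin{equation}\label{ims}
\int|\db(\chi_R\theta)|^2-T\int(\chi_R\theta)^2=\int\theta^2|\db\chi_R|^2\longrightarrow0\qquad(R\to\infty).
\end{equation}
So $\nabla\theta\in L^2$. It follows that $\int\chi_R\Delta\theta\to0$, so $\theta$ has mean zero.

\begin{prop}\label{mats}
The map $\xi\mapsto\theta_\xi$ is a complex linear isomorphism from $\Lie(\Gamma)$ to $\cE\oplus\bC$.
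\end{prop}

\begin{proof}
The identity matrix maps to the constant $1/m$. If $\theta_\xi=0$ then $v_\xi$ vanishes on $W$. As $W$ is irreducible and spans $\bP^N$, the matrix $\xi$ is then scalar, hence zero. It remains to identify the image.

\medskip\noindent{\bf Step 1:} {\it $\theta_\xi\in\cE\oplus\bC$ for $\xi\in\Lie(\Gamma)$.}
Since $T\neq0$, we can add a scalar to $\xi$ so that $c(\xi)=(1-T)a(\xi)$. By (\ref{eigen}) we only need to show that $\theta_\xi$ is bounded. Take $s$ real. The right hand side of (\ref{pull}) is now $-T\psi_s$, so the inequality $\log y\leq y-1$ gives $\Delta\psi_s\geq-T\psi_s$. Since $\psi_{-s}=-\psi_s\circ g_{-s}$, Lemma \ref{moser} shows that $M_s=\sup|\psi_s|=\sup|\psi_{-s}|$ satisfies
$$M_s\leq C(\|\psi_s\|+\|\psi_{-s}\|).$$
At each point of $U$ we have $\psi_s/s\to2{\rm Re}\,\theta_\xi$ as $s\to0$. Suppose $M_s/|s|\to\infty$ along a sequence $s\to0$. Then $\psi_{\pm s}/M_s$ tends to zero pointwise and boundedly, hence in $L^2$, contrary to the inequality above. So $M_s=O(|s|)$, and ${\rm Re}\,\theta_\xi$ is bounded. The same applies to $i\xi$.

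\medskip\noindent{\bf Step 2:} {\it for real $\theta\in\cE$, the field ${\rm grad}\,\theta$ is holomorphic.}
We integrate by parts on the compact manifolds $X_i$, where Bochner's formula gives
\begin{equation}\label{boch}
\|\db\,{\rm grad}f\|^2\leq\|\Delta f\|^2-t_i\|\db f\|^2.
\end{equation}
In particular the non-zero eigenvalues of $-\Delta$ on $X_i$ are at least $t_i$. Transplant $\chi_R\theta$ to $X_i$ and subtract its mean, letting $R\to\infty$ sufficiently slowly as $i\to\infty$. By (\ref{ims}) we obtain functions $f_i$ of mean zero which converge to $\theta$ on compact subsets of $U$, with
$$\epsilon_i=\|\db f_i\|^2-t_i\|f_i\|^2\to0.$$
Expand in eigenfunctions, $f_i=\sum_\mu f_{i,\mu}$. Then $\epsilon_i=\sum(\mu-t_i)\|f_{i,\mu}\|^2$ is a sum of non-negative terms. Let $f_i'$ be the part of $f_i$ with $\mu\leq t_i+1$. Then $\|f_i-f_i'\|^2\leq\epsilon_i$, and (\ref{boch}) gives $\|\db\,{\rm grad}f_i'\|^2\leq2\epsilon_i$. Passing to the limit in the sense of distributions, $\db\,{\rm grad}\,\theta=0$ on $U$.

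\medskip\noindent{\bf Step 3:} {\it such a $\theta$ lies in the image.}
The field $v={\rm grad}\,\theta$ is in $L^2$ for $\omega$, hence for $\omega_{FS}$. So it extends holomorphically to $W_\reg$. It acts by Lie derivative on $H^0(W_\reg,K^{-m})$, which by Lemma \ref{normal} is the space of linear forms. Therefore $v=v_\xi$ for a matrix $\xi$ whose flow preserves $W$. The function $\theta_\xi-\theta$ is holomorphic on $U$, and it is in $L^2$ because $|v(u)|\leq C|v|$. It too extends to $W_\reg$, and so is constant. After adding a scalar to $\xi$ we have $\theta_\xi=\theta$.

If $T=1$ we are done. If $T<1$, then (\ref{eigen}) shows that there is a constant $a$ with $\langle A(\xi-a)Z,AZ\rangle=0$ on the cone over $U$. A function holomorphic in $Z$ and antiholomorphic in $Z'$ is determined by its values on the diagonal. So $\langle A(\xi-a)Z,AZ'\rangle=0$ for all $Z,Z'$ in this cone, and hence for all $Z,Z'\in\bC^{N+1}$. Thus $A\xi=aA$ and $\xi\in\Lie(\Gamma)$.
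\end{proof}

By the proposition, $\Lie(\Gamma)$ is spanned over $\bC$ by elements $\xi$ with $\theta_\xi$ purely imaginary. For such $\xi$ and real $s$ we have $\frac d{ds}\psi_s=2{\rm Re}\,\theta_\xi\circ g_s=0$ along each trajectory which stays in $U$. Almost every trajectory does, as $W\setminus U$ has real codimension at least two. So $\psi_s=0$. This means that $g_s$ preserves $\omega$ and the norm
$$\ell\mapsto\Bigl(\int_U|\ell(Z)|^2|Z|^{-2}e^{-mu}\Bigr)^{1/2}$$
on linear forms. The elements of $\Gamma$ preserving this norm therefore form a compact subgroup whose Lie algebra spans $\Lie(\Gamma)$ over $\bC$. Hence the algebraic group $\Gamma$ is reductive.

\medskip

We turn to the Futaki invariant. Let $\lambda(z)=z^\xi$ be a one-parameter subgroup preserving $W$. Let $d_k=\dim H^0(W,\cO(k))$, and let $w_k$ be the total weight of the action $s\mapsto\lambda(z)^*s$ on this space. One defines $F_0$ and $\Fut(W,\lambda)=F_1$ by
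\begin{equation}\label{fut}
\frac{w_k}{kd_k}=F_0+F_1k^{-1}+O(k^{-2}).
\end{equation}
(With this sign convention the degeneration of a conic to a pair of lines has $F_1=1/4>0$.) Choose a Hermitian norm on $\bC^{N+1}$ for which $\xi$ is self-adjoint, and use it from now on to define $\omega_{FS}$. We keep $\log|Z|^2+mu$ fixed, so $u$ changes by a smooth function on $\bP^N$. This leaves $\omega$ and $\theta_\xi$ unchanged, and the bounds (\ref{bounds}) still hold. We use two standard formulae:
\begin{equation}\label{RR}
F_0=\frac1{\int_W\omega_{FS}^n}\int_W\frac{\langle\xi Z,Z\rangle}{|Z|^2}\,\omega_{FS}^n,\qquad F_1=\frac{F_0-c(\xi)}{2m}.
\end{equation}
The first is the leading term of the equivariant Riemann-Roch formula, and holds for any invariant subvariety \cite{Do05}. The second is proved in Appendix 2.

We claim that $F_0$ is the mean of $m\theta_\xi$ on $(U,\omega)$ when $\xi\in\Lie(\Gamma)$. For $0\leq y\leq1$ put
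$$\omega_y=(1-y)\omega_{FS}+y\omega,\qquad\theta_y=(1-y)\frac{\langle\xi Z,Z\rangle}{m|Z|^2}+y\theta_\xi,$$
so that $\iota_{v_\xi}\omega_y=i\db\theta_y$. Contracting the identity $\p u\wedge\omega_y^n=0$ with $v_\xi$ gives $v_\xi(u)\,\omega_y^n=n\,i\p u\wedge\db\theta_y\wedge\omega_y^{n-1}$. Hence
$$\frac{\p}{\p y}(\theta_y\omega_y^n)=-n\,d\bigl(\theta_y\,i\p u\wedge\omega_y^{n-1}\bigr).$$
The form in brackets on the right is bounded with respect to $\omega$, by (\ref{bounds}) and Proposition \ref{mats}. Multiply by $\chi_R$, integrate over $U$ and over $y$, and let $R\to\infty$. By (\ref{cut}) we get $\int\theta_0\,\omega_{FS}^n=\int\theta_\xi\,\omega^n$. The case $\xi={\rm Id}$ shows that the two volumes agree, and the claim follows.

Elements of $\cE$ have mean zero, so (\ref{eigen}) now gives $TF_0=c(\xi)-(1-T)a(\xi)$. Equivalently, $F_0-c(\xi)=(1-T)(F_0-a(\xi))$. With (\ref{RR}) this completes the proof of Theorem \ref{group}.

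\section{Completion of the proof of Theorem \ref{main}}

A test configuration for $X$, in the sense of \cite{CDS}, is given by an embedding $X\subset\bP^N$ by some $|-mK_X|$ and a one-parameter subgroup $\lambda$ of $GL(N+1,\bC)$, such that the flat limit $X_0=\lim_{z\to0}\lambda(z)X$ is a normal variety with log terminal singularities.

\begin{defn}
$X$ is K-stable if $\Fut(X_0,\lambda)\geq0$ for every test configuration, with equality only when $X_0$ is isomorphic to $X$.
\end{defn}

Suppose that $X$ is K-stable.

\medskip\noindent{\bf Step 1:} Equation (\ref{path}) has a solution at $t=0$, by Yau's theorem \cite{Ya}. The set of $t\in[0,1)$ for which it has a solution is open, by Aubin's application of the implicit function theorem \cite{Au}. Let $T\in(0,1]$ be the supremum of this set. If $T<1$ then there is no solution at $T$. Choose solutions with $t_i\to T$, $t_i<1$, and let $W,A,\Gamma$ be as in Theorems \ref{limit} and \ref{group}.

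\medskip\noindent{\bf Step 2:} We realise $W$ as the central fibre of a test configuration. This uses a known consequence of Luna's slice argument (see \cite{Do12}), which is proved in Appendix 1.

\begin{lem}\label{luna}
Let a complex algebraic group ${\cal G}$ act linearly on a projective space, and let $y$ lie in the closure of an orbit ${\cal G}x$. If the stabiliser of $y$ is reductive, then it contains a one-parameter subgroup $\lambda$ such that $\lim_{z\to0}\lambda(z)gx=y$ for some $g\in{\cal G}$.
\end{lem}

Take ${\cal G}=GL(N+1,\bC)$. If $T=1$, apply the lemma to the Hilbert points of $X$ and $W$. If $T<1$, let ${\cal G}$ act on the product of the Hilbert scheme with the projective space of matrices by
$$g\cdot(Y,[B])=(gY,[Bg^{-1}]).$$
This product embeds equivariantly in a projective space. We have $A_i^{-1}\cdot(X,[{\rm Id}])=(X_i,[A_i])\to(W,[A])$, and the stabiliser of the limit is $\Gamma$. In both cases we obtain $g\in{\cal G}$ and $\lambda(z)=z^\xi$ in $\Gamma$ with $\lambda(z)gX\to W$. Since $W$ is $\bQ$-Fano, this is a test configuration. When $T<1$ we also have $[g^{-1}\lambda(z)^{-1}]\to[A]$.

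\medskip\noindent{\bf Step 3:} Suppose that $T<1$. Let $a$ be the largest eigenvalue of $\xi$. As $z\to0$, the matrix $z^a\lambda(z)^{-1}$ tends to the projection $\Pi$ onto the $a$-eigenspace. So $[A]=[g^{-1}\Pi]$, and $a(\xi)=a$.

If $\xi$ is not scalar, then $F_0<a$ by (\ref{RR}), because $W$ lies in no hyperplane. Theorem \ref{group} gives $\Fut(W,\lambda)<0$, contrary to K-stability. If $\xi$ is scalar, then $A$ is invertible and maps $W$ onto $X$. In that case $U=W$, and (\ref{MA}) says that $\Ric(\omega)=T\omega+(1-T)A^*\alpha$. This gives a solution of (\ref{path}) at $T$, contrary to Step 1. Hence $T=1$.

\medskip\noindent{\bf Step 4:} Since $T=1$, Theorem \ref{group} gives $\Fut(W,\lambda)=0$. By K-stability $W$ is isomorphic to $X$. In particular $W$ is smooth, and $|\Omega|^{2/m}$ is a smooth positive volume form on it. The function $u$ extends to a bounded $\omega_{FS}$-plurisubharmonic function on $W$. The Monge-Amp\`ere measure of such a function puts no mass on proper analytic subsets, so
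$$(\omega_{FS}+\dbd u)^n=e^{-u}|\Omega|^{2/m}$$
holds on all of $W$. On a compact K\"ahler manifold, a bounded plurisubharmonic solution of a Monge-Amp\`ere equation is smooth whenever the density is a smooth positive function of the point and of $u$ \cite{ST}. Thus $\omega$ is a smooth K\"ahler metric on $W\cong X$ with $\Ric(\omega)=\omega$, and Theorem \ref{main} is proved.

\section{Appendix 1: Proof of Lemma \ref{luna}}

Write $\Gamma$ for the stabiliser of $y$. By reductivity the line $y$ has a $\Gamma$-invariant complement. This gives an affine chart $V$, with origin $y$, on which $\Gamma$ acts linearly. Choose a $\Gamma$-invariant linear complement $S\subset V$ to the tangent space of ${\cal G}y$. Let $S^0\subset S$ be the set of points at which the ${\cal G}$-orbit is transverse to $S$. It is a $\Gamma$-invariant Zariski open neighbourhood of $y$ in $S$.

The action map on ${\cal G}\times S$ is a submersion at $(1,y)$. So $y$ lies in the closure of $Y={\cal G}x\cap S^0$. By transversality $Y$ is smooth, of pure dimension
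$$\dim{\cal G}x-\dim{\cal G}y=\dim\Gamma-\dim{\cal G}_x,$$
where ${\cal G}_x$ is the stabiliser of $x$. The stabiliser in $\Gamma$ of a point of $Y$ lies in a conjugate of ${\cal G}_x$. Hence each $\Gamma$-orbit in $Y$ has dimension at least $\dim Y$, and so is open. There are therefore only finitely many such orbits, and one of them has the origin $y$ in its closure. The Hilbert-Mumford criterion, applied to the representation $S$ of $\Gamma$, provides $\lambda$.

\section{Appendix 2: The Futaki invariant of a $\bQ$-Fano variety}

We prove the second formula in (\ref{RR}), which is a case of the intersection formula of Odaka and X. Wang (see \cite{BHJ}). The action of $\lambda$ on $W$ has a natural lift to $K_W^{-m}$. Under the isomorphism with $\cO(1)$ given by $\Omega$, passing to this lift subtracts $kc(\xi)$ from each weight on $H^0(W,\cO(k))$. This replaces $F_0$ by $F_0-c(\xi)$ and does not change $F_1$. So we must show that $F_1=F_0/(2m)$ for the natural lift.

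Let ${\cal W}=(\bC^2\setminus\{0\})\times_{\bC^*}W$ be the associated bundle over $\bP^1$. Put $M=-K_{{\cal W}/\bP^1}$, $V=(-K_W)^n$ and $j=mk$. For large $k$, the direct image of $\cO(jM)$ is a sum of line bundles whose degrees are the weights, up to one overall sign, and the higher direct images vanish. So $\chi({\cal W},jM)=d_k\pm w_k$. The class $-K_{\cal W}$ is $M$ plus twice a fibre. The first two terms of the Riemann-Roch formula are valid on normal projective varieties \cite{BHJ}, and they give
$$d_k\pm w_k=\frac{M^{n+1}}{(n+1)!}j^{n+1}+\frac{M^{n+1}+2V}{2\,n!}j^n+O(j^{n-1}),$$
$$d_k=\frac{Vj^n}{n!}\Bigl(1+\frac n{2j}+O(j^{-2})\Bigr).$$
Subtracting,
$$\pm w_k=\frac{M^{n+1}j^{n+1}}{(n+1)!}\Bigl(1+\frac{n+1}{2j}\Bigr)+O(j^{n-1}).$$
Therefore $w_k/(kd_k)=F_0\bigl(1+\frac1{2mk}\bigr)+O(k^{-2})$, as required.

\begin{thebibliography}{99}
\bibitem{An} M. Anderson, On the topology of complete manifolds of nonnegative Ricci curvature, Topology 29 (1990).
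\bibitem{Au} T. Aubin, R\'eduction du cas positif de l'\'equation de Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes \`a la d\'emonstration d'une in\'egalit\'e, J. Funct. Anal. 57 (1984).
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties, J. Reine Angew. Math. 751 (2019).
\bibitem{BBJ} R. Berman, S. Boucksom, M. Jonsson, A variational approach to the Yau-Tian-Donaldson conjecture, J. Amer. Math. Soc. 34 (2021).
\bibitem{Be} B. Berndtsson, A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry, Invent. Math. 200 (2015).
\bibitem{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs, Ann. Inst. Fourier 67 (2017).
\bibitem{CY} J. Cheeger, S.-T. Yau, A lower bound for the heat kernel, Comm. Pure Appl. Math. 34 (1981).
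\bibitem{CDS} X. Chen, S. Donaldson, S. Sun, K\"ahler-Einstein metrics on Fano manifolds, I, II, III, J. Amer. Math. Soc. 28 (2015). Part III is arXiv:1302.0282.
\bibitem{CSW} X. Chen, S. Sun, B. Wang, K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability, Geom. Topol. 22 (2018).
\bibitem{Cr} C. Croke, Some isoperimetric inequalities and eigenvalue estimates, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).
\bibitem{DSz} V. Datar, G. Sz\'ekelyhidi, K\"ahler-Einstein metrics along the smooth continuity method, Geom. Funct. Anal. 26 (2016).
\bibitem{Do05} S. Donaldson, Lower bounds on the Calabi functional, J. Differential Geom. 70 (2005).
\bibitem{Do12} S. Donaldson, Stability, birational transformations and the K\"ahler-Einstein problem, Surv. Differ. Geom. 17 (2012).
\bibitem{DS} S. Donaldson, S. Sun, Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, Acta Math. 213 (2014).
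\bibitem{HSU} H. Hess, R. Schrader, D. Uhlenbrock, Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds, J. Differential Geom. 15 (1980).
\bibitem{Li12} C. Li, K\"ahler-Einstein metrics and K-stability, Ph.D. thesis, Princeton University, 2012.
\bibitem{Li22} C. Li, $G$-uniform stability and K\"ahler-Einstein metrics on Fano varieties, Invent. Math. 227 (2022).
\bibitem{LX} C. Li, C. Xu, Special test configuration and K-stability of Fano varieties, Ann. of Math. 180 (2014).
\bibitem{LY} P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986).
\bibitem{LS} G. Liu, G. Sz\'ekelyhidi, Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below, Geom. Funct. Anal. 32 (2022).
\bibitem{LXZ} Y. Liu, C. Xu, Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, Ann. of Math. 196 (2022).
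\bibitem{Ni} L. Ni, The entropy formula for linear heat equation, J. Geom. Anal. 14 (2004).
\bibitem{Sk} H. Skoda, Morphismes surjectifs de fibr\'es vectoriels semi-positifs, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem{Sz} G. Sz\'ekelyhidi, The partial $C^0$-estimate along the continuity method, J. Amer. Math. Soc. 29 (2016).
\bibitem{ST} G. Sz\'ekelyhidi, V. Tosatti, Regularity of weak solutions of a complex Monge-Amp\`ere equation, Anal. PDE 4 (2011).
\bibitem{Ti97} G. Tian, K\"ahler-Einstein metrics with positive scalar curvature, Invent. Math. 130 (1997).
\bibitem{Ti15} G. Tian, K-stability and K\"ahler-Einstein metrics, Comm. Pure Appl. Math. 68 (2015).
\bibitem{Tr} A. Trusiani, A solution to the Yau-Tian-Donaldson conjecture through special Fujita approximations, arXiv:2605.30063.
\bibitem{Wa} Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations, Math. Res. Lett. 19 (2012); arXiv:1111.0902.
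\bibitem{Ya} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I, Comm. Pure Appl. Math. 31 (1978).
\bibitem{Zh} K. Zhang, A quantization proof of the uniform Yau-Tian-Donaldson conjecture, J. Eur. Math. Soc. 26 (2024).
\end{thebibliography}

\end{document}
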